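\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\newtheorem{corIntro}[thmIntro]{Corollary}
\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{pbm}[lma]{Problem}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ca}{C*-al\-ge\-bra}
\DeclareMathOperator{\TT}{T}
\DeclareMathOperator{\St}{St}
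\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Order and traces on simple, nuclear C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 19K14, 46L35, 46L80. Secondary 06F20, 46L05, 55R40.}
\keywords{traces, ordered K-theory, perforation, Elliott invariant, Toeplitz--Pimsner algebra}

\begin{abstract}
We determine the range of the Elliott invariant on unital, simple, separable, nuclear, stably finite \ca{s}.
Every countable, simple ordered abelian group occurs as $K_0$, whatever its perforation and its torsion.
It occurs together with any countable $K_1$-group, any metrizable Choquet simplex of traces, and any pairing that reaches all states.
This removes the hypothesis of weak unperforation from Elliott's range theorem.

Some of these groups violate a local-global principle that holds for vector bundles.
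We realize them using iterated Toeplitz--Pimsner algebras in which torsion classes are detected by rational Chern classes.
\end{abstract}

\maketitle

\section{Introduction}

The comparison of projections by traces goes back to Murray and von Neumann, who showed that the trace of a finite factor determines the order of its projections.
Villadsen \cite{Vil98} discovered that this fails for simple, nuclear \ca{s}, and the failure has shaped their structure theory ever since.
Where strict comparison does hold, it is now known to force pureness \cite{Thi26} and absorption of the Jiang--Su algebra $\JS$ \cite{OAI26}.

Antoine, Perera, Robert and Thiel \cite{APRT24} measured the gap between order and traces in general.
They proved that the limit quasitraces on an ultrapower are dense exactly when inequalities between ranks become inequalities in the Cuntz semigroup after a controlled amplification.
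Their arguments apply to abstract ordered semigroups, and do not address which order structures come from \ca{s}.
We take up this question for projections:
What constraints relate the ordered $K_0$-group of a simple, nuclear \ca{} to its traces?

Let us recall the known constraints.
An \emph{ordered group} is an abelian group $G$ with a submonoid $G^+$ such that $G^+\cap(-G^+)=\{0\}$ and $G^+-G^+=G$.
It is \emph{simple} if every nonzero element of $G^+$ is an order unit.
We say that a tuple
\[
(G,G^+,u,G',T,\rho)
\]
is \emph{admissible} if $(G,G^+)$ is a countable, simple ordered group, $u\in G^+\setminus\{0\}$, $G'$ is a countable abelian group, $T$ is a metrizable Choquet simplex, and $\rho$ is a continuous, affine surjection from $T$ onto the state space $\St(G,G^+,u)$.

The \emph{Elliott invariant} of a unital \ca{} $A$ consists of $(K_0(A),K_0(A)^+,[1])$, the group $K_1(A)$, the tracial state space $\TT(A)$, and the pairing $\tau\mapsto\tau_*$.
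It is admissible whenever $A$ is simple, separable, nuclear and stably finite.
Surjectivity of the pairing is due to Blackadar--R{\o}rdam \cite{BR92} and Haagerup \cite{Haa14}.

Elliott \cite{Ell96} realized every admissible tuple in which $G$ is \emph{weakly unperforated}, meaning that $kg\in G^+\setminus\{0\}$ for some $k\geq1$ implies $g\in G^+$; see also \cite[Theorem~1.2]{Li20}.
Beyond this, the literature treats special families.
R{\o}rdam and Villadsen \cite{RV98} realized $\ZZ$ with the cone $\{0,n,n+1,\ldots\}$ by simple \ca{s}, and Elliott and Villadsen \cite{EV00} did so with nuclear ones.
Toms obtained further cones on $\ZZ$ \cite{Tom03}, and certain perforated cones on subgroups of $\QQ$ \cite{Tom04}.
Our main result shows that there are no further constraints.

\begin{thmIntro}
\label{thmA}
For a tuple $\mathcal{E}=(G,G^+,u,G',T,\rho)$, the following are equivalent:
\begin{enumerate}[{\rm (i)}]
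\item $\mathcal{E}$ is admissible.
\item $\mathcal{E}$ is isomorphic to the Elliott invariant of a unital, simple, separable, nuclear, stably finite \ca.
\end{enumerate}
\end{thmIntro}

Already for cyclic groups, this says that the set of amplifications under which an inequality between traces becomes an inequality in $K_0$ can be any numerical semigroup.

\begin{corIntro}
Let $S\subseteq\NN$ be a submonoid with finite complement.
Then there is a unital, simple, separable, nuclear \ca{} $A$ with a unique tracial state such that $(K_0(A),K_0(A)^+)\cong(\ZZ,S)$.
\end{corIntro}

Torsion presents a difficulty of a different kind.
Order $\ZZ\oplus\ZZ/6$ by the monoid generated by $x=(1,0)$ and $y=(1,1)$.
This group is simple, $6x=6y$, and $3y-2x$ is not positive.
In an AH algebra, however, positive classes with $6x=6y$ always satisfy $3y-2x\geq0$; see Proposition~\ref{prp:localGlobal}.
So this group does not even order-embed in the $K_0$-group of an AH algebra.

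We therefore do not impose the relations of $G$ on vector bundles.
We place bundles around a long circle, and let a relation hold at each position only up to a line bundle that is handed on to the next position.
Over an arc, a torsion class then has Chern polynomial $((s+y)/s)^{a/m}$, which is visible rationally.
Elements of the resulting \ca{} are limits of operators that move positions by a bounded amount, so an obstruction over a long arc rules out positivity.
The elements of $G^+$ are made positive one at a time, by attaching further bundles along tautological lines.
This produces trees of unbounded size, but their depth at each single position is bounded, and that is enough for nuclearity.

The outcome is a simple, nuclear \ca{} whose $K_0$-group contains $G$ with the right order.
The next result, which uses an approximation property given in Definition~\ref{dfn:corners}, removes the unwanted classes and traces.

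\begin{thmIntro}[\ref{thm:surgery}]
Let $B$ be a unital, simple, separable, nuclear \ca{} with large finite-dimensional corners, and let $C$ be a simple, nuclear, infinite-dimensional, unital sub-\ca{} of $B\otimes\JS$.
Then there is a unital, simple, separable, nuclear \ca{} with the K-groups, traces and pairing of $C$, in which a $K_0$-class is positive if and only if it is positive both in $C$ and in $B$.
\end{thmIntro}

Several ingredients come from earlier work.
The use of Chern classes, and of point evaluations twisted by line bundles over large projective spaces, is due to Villadsen \cite{Vil98,Vil99}.
Such obstructions were carried into crossed products by R{\o}rdam \cite{Ror03} and by Giol and Kerr \cite{GK10}; the latter also test them on long intervals.
Shifts twisted by line bundles are studied in \cite{AAFGJSV24}.
Cutting down K-theory with an algebra of paths, and then restoring simplicity, follows the pattern of \cite{Ell96,EV00}.

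The paper is organized as follows.
Section~\ref{sec:chern} collects the facts on Chern classes.
In Section~\ref{sec:networks} we introduce the building blocks and prove that they are nuclear.
In Section~\ref{sec:system} we assemble them into a simple \ca, and in Section~\ref{sec:order} we show that $G$ order-embeds in its $K_0$-group.
Section~\ref{sec:surgery} contains the proofs of the two theorems above.

\section{Chern classes and positivity}
\label{sec:chern}

In this section we set up the obstruction to positivity.
Spaces are connected, finite CW-complexes, and bundles are complex and Hermitian.
We do not distinguish a bundle from its class in $K^0$.

\begin{pgr}[Obstructed classes]
\label{pgr:obstructed}
For $\xi\in K^0(X)$ of rank $r$, set
\[
c_\xi(s)=\sum_{k\geq0}c_k(\xi)s^{r-k}\in H^{\mathrm{even}}(X;\QQ)[s,s^{-1}].
\]
Then $c_{\xi+\eta}=c_\xi c_\eta$, and $c_{L\otimes\xi}(s)=c_\xi(s+c_1(L))$ for a line bundle $L$.
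Here $(s+y)^b$ means $s^b(1+y/s)^b$, expanded by the binomial series, for nilpotent $y$.

We call $\xi$ \emph{obstructed} if $c_\xi$ is not a polynomial in $s$.
A bundle $E$ is never obstructed.
Consequently, if $\xi+E$ is obstructed, then so is $\xi$.
\end{pgr}

The next lemma lets us add a copy of a prescribed line bundle $L$ to a bundle without losing an obstruction.

\begin{lma}
\label{lma:graft}
Let $\eta\in K^0(X)$ be obstructed, and let $L$ be a line bundle on $X$.
Let $\xi\in K^0(X')$, and let $E$ be a nonzero bundle on $X'$ such that $\xi-E$ is obstructed.
Let $L_0\subseteq E$ be the tautological line bundle on $\PP(E)$.
Then, over $X\times\PP(E)$, the class $\eta+L\otimes L_0^*\otimes\xi$ is obstructed, and $L$ embeds in $L\otimes L_0^*\otimes E$.
\end{lma}
\begin{proof}
The last claim is clear.
Set $\zeta=L_0^*\otimes\xi$ and $x=c_1(L_0^*)$.
Let $r$ be the rank of $\zeta$, and let $d$ be maximal with $c_d(\zeta)\neq0$.

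Suppose that $d<r$.
Then $c_\zeta$ is a polynomial that vanishes at $0$, so $c_\xi(s)=c_\zeta(s-x)$ is a polynomial that vanishes at $x$.
Since $H^*(\PP(E))=H^*(X')[x]/(c_E(x))$, it follows that $c_E$ divides $c_\xi$ in $H^*(X')[s]$.
This is impossible because $\xi-E$ is obstructed.
Thus $d\geq r$.

The K\"unneth component of $c_\eta c_{L\otimes\zeta}$ of degree $2d$ in $\PP(E)$ is
\[
c_\eta(s)\,(s+c_1(L))^{r-d}\otimes c_d(\zeta).
\]
If it were a polynomial, then $c_\eta$ would be one as well.
\end{proof}

\begin{lma}
\label{lma:fraction}
In $\QQ[z_1,\ldots,z_p]/(z_1^2,\ldots,z_p^2)$, set $y_0=0$ and $y_c=z_1+\cdots+z_c$.
Let $b_0,\ldots,b_p\in\QQ$ satisfy $b_1,\ldots,b_{p-1}\in\ZZ$ and $b_p\notin\ZZ$, and assume that $b=\sum_cb_c$ is an integer smaller than $p$.
Then $\prod_{c=0}^p(s+y_c)^{b_c}$ is not a polynomial in $s$.
\end{lma}
\begin{proof}
The coefficient of $z_p$ is $b_p$ times a product of the same shape in $p-1$ variables, with last exponent $b_{p-1}+b_p-1$.
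By induction, the coefficient of $z_1\cdots z_p$ is $s^{b-p}$ times a product of $p$ nonintegers.
\end{proof}

The following application of Zabrodsky's mixing of homotopy types is not used later.
It explains why homogeneous building blocks do not suffice.

\begin{prp}
\label{prp:localGlobal}
Let $A$ be an AH algebra, and let $x,y\in K_0(A)^+$ satisfy $6x=6y$.
Then $3y-2x\in K_0(A)^+$.
\end{prp}
\begin{proof}
By continuity, we may assume that $x$ and $y$ are bundles of rank $r$ on a space~$X$.
They have the same rational Chern classes, so their classifying maps become homotopic in $BU(r)_\QQ$.
The space $BU(r)$ is the homotopy pullback of $BU(r)_{(2)}$ and $BU(r)[\frac12]$ over $BU(r)_\QQ$; see \cite[Chapter~8]{MP12}.
Hence, there is a bundle $W$ whose class agrees with $y$ in $K^0(X)\otimes\ZZ_{(2)}$ and with $x$ in $K^0(X)\otimes\ZZ[\frac12]$.
The class $3y-2x=y+2(y-x)=x+3(y-x)$ has the same two localizations, and so it equals $W$.
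\end{proof}

\section{Networks and their C*-algebras}
\label{sec:networks}

In this section we define the building blocks and prove that they are nuclear; see Proposition~\ref{prp:nuclear}.
We fix integers $n\geq1$ and $r_1,\ldots,r_n\geq1$.

\begin{pgr}[Types]
A \emph{type} $t$ consists of a space $Y_t$ and, for $j=1,\ldots,n$, bundles
\[
P_j^+,\quad P_j^-,\quad \Delta_j,\quad I_j,\quad O_j
\]
on $Y_t$, where $P_j^-$ is given as an orthogonal sum of line bundles.
We fix a finite set $\cT$ of types.

Later, $P_j^+-P_j^-+\Delta_j$ will represent the $j$-th generator of $G$, and $O_j-I_j$ will be the error in the $j$-th relation.
\end{pgr}

\begin{dfn}
A \emph{network} over $\cT$ consists of the following data.
\begin{itemize}
\item
A space $X$, an integer $\ell\geq1$, and a finite set $V$ of \emph{nodes}.
Each node $\nu$ has a type $t(\nu)\in\cT$, a map $f_\nu\colon X\to Y_{t(\nu)}$, a line bundle $L_\nu$ on $X$, and a \emph{position} in $\ZZ/\ell$.
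For a bundle or class $E$ on $Y_{t(\nu)}$, we write $E(\nu)=L_\nu\otimes f_\nu^*E$.
\item
For each $j$, a unitary $s_j\colon\bigoplus_\nu O_j(\nu)\to\bigoplus_\nu I_j(\nu)$.
We write $\nu\to\mu$ if some $s_j$ has a nonzero component from $O_j(\nu)$ to $I_j(\mu)$.
\item
For each $j$, an isometry $d_j\colon\bigoplus_\nu P_j^-(\nu)\to\bigoplus_\nu P_j^+(\nu)$.
\item
For each of the given line summands $a$ of $P_j^-(\nu)$, a set $S_a\subseteq V\setminus\{\nu\}$.
We call $a$ a \emph{line} of \emph{label} $j$, give it the position of $\nu$, and set $S_a^+=S_a\cup\{\nu\}$.
For lines of equal label, we write $b\prec a$ if $S_b^+\subseteq S_a$.
\end{itemize}
These are subject to the following conditions.
\begin{enumerate}
\item[(N1)]
For each $\mu$ there is at most one $\nu$ with $\nu\to\mu$, and then $\nu$ and $\mu$ have equal or adjacent positions.
\item[(N2)]
Let $a$ be a line of label $j$.
Then $d_j$ maps $a$ into the sum of the $P_j^+(\mu)$ with $\mu\in S_a$ at the position of $a$.
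If $\nu\to\mu$, then $S_a$ contains both or neither of $\nu,\mu$.
If $b$ is a line of smaller label, then $S_b^+$ is contained in $S_a$ or disjoint from it.
\item[(N3)]
Distinct, incomparable lines $a,b$ of equal label satisfy $S_b^+\cap S_a=\varnothing$.
A $\prec$-chain of lines of label $j$ has at most $r_j$ members at any one position.
\end{enumerate}
A \emph{$k$-linked network} is defined in the same way, except that $d_j$ and $S_a$ are given only for labels $j\leq k$.
\end{dfn}

We can pull back a network, tensor it with a line bundle, and form the disjoint union of networks with the same $X$ and $\ell$.

\begin{pgr}[The \ca{} of a set of networks]
\label{pgr:algebra}
Given a set of networks over $\cT$, let $\mathcal{M}$ be the bounded product, over this set, of the \ca{s} of continuous sections of $\End(\bigoplus_\nu L_\nu)$.
Let $\cD\subseteq\mathcal{M}$ be the commutative subalgebra of all diagonal elements.
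The maps $f_\nu$ induce a unital $*$-homomorphism $\bigoplus_tC(Y_t)\to\cD$.

We realize the bundles of each type as projections in a matrix algebra over $C(Y_t)$.
Then $s_j$ and $d_j$ are matrices over $\mathcal{M}$.
We let $\cA$ be the \ca{} generated by $\cD$ and the entries of these matrices.
A word of length $R$ in the generators and their adjoints moves positions by at most $R$, in every network.
\end{pgr}

\begin{lma}
\label{lma:pimsner}
Let $N\subseteq\mathcal{M}$ be a unital, nuclear sub-\ca, and let $\Sigma\subseteq\mathcal{M}$ satisfy $\sigma^*N\sigma'\subseteq N$ for all $\sigma,\sigma'\in\Sigma$.
Then $C^*(N,\Sigma)$ is nuclear.
\end{lma}
\begin{proof}
The closed span of $N\Sigma N$ is a C*-correspondence over $N$, and $C^*(N,\Sigma)$ is a quotient of its Toeplitz--Pimsner algebra \cite{Pim97}.
Toeplitz--Pimsner algebras over nuclear \ca{s} are nuclear \cite[Theorem~4.6.25]{BO08}, and nuclearity passes to quotients.
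\end{proof}

\begin{prp}
\label{prp:nuclear}
The \ca{} $\cA$ is nuclear.
\end{prp}
\begin{proof}
Fix $w\geq2$.
In each network, remove some positions so that the remaining ones form \emph{arcs} of length at most $2w$.
If $\ell\leq2w$, we remove none or one, and regard the rest as a single arc.
Let $\chi\in\cD$ be the indicator of the nodes at the remaining positions.
Let $\cA^\chi$ be generated by $\cD$ and the entries of $\chi s_j\chi$ and $d_j\chi$ for $j\leq n$.
All of these operators preserve each arc.

\smallskip

\emph{We show that $\cA^\chi$ is nuclear.}
By (N1), the entries of the $\chi s_j\chi$ satisfy $\sigma^*\cD\sigma'\subseteq\cD$.
By Lemma~\ref{lma:pimsner}, they generate a nuclear algebra together with $\cD$.

For a line $a$ of label $j$ in an arc $J$, define its \emph{height} as the largest size of a $\prec$-chain of lines in $J$ with top element $a$.
By (N3), this is at most $2wr_j$.
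The projection $p_{j,h}$ onto the sum of the lines of label $j$ and height $h$ is a matrix over~$\cD$.
We adjoin the entries of the finitely many matrices $d_jp_{j,h}$, in lexicographic order of $(j,h)$.

Let $N$ be the algebra obtained before step $(j,h)$.
For a line $a$ of label $j$ and height $h$ in an arc $J$, let $H_a$ be the sum of the $L_\mu$ with $\mu\in S_a$ positioned in $J$.
We claim that $H_a$ reduces $N$.
For $\cD$, for the $\chi s_i\chi$, and for lines of smaller label, this follows from (N2).
A line $b$ in $J$ of label $j$ and smaller height cannot satisfy $a\prec b$.
By (N3), $S_b^+$ is therefore contained in $S_a$ or disjoint from it, and the claim follows.

Distinct lines of label $j$ and height $h$ lie in different arcs or are incomparable.
Hence, the bundles $H_a$ are pairwise orthogonal.
An entry of $d_jp_{j,h}$ maps $L_\nu$ into the sum of those $H_a$ for which $a$ is a line at $\nu$.
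It follows that any two entries satisfy $\sigma^*N\sigma'\subseteq\cD$, and Lemma~\ref{lma:pimsner} applies again.

\smallskip

\emph{We show that $\cA$ is nuclear.}
In each network with $\ell>2w$, choose a set of positions whose consecutive distances lie between $w$ and $2w$; in the other networks choose the empty set.
For $o=1,\ldots,w$, let $\chi_o$ be obtained by removing the translate of this set by $o$.
Given $R\geq1$, let $\chi_o'\in\cD$ be the indicator of the nodes at distance more than $R$ from that translate.
Then
\[
\Big\|\frac1w\sum_o(1-\chi_o')\Big\|\leq\delta:=\frac{2(2R+1)}{w}.
\]
If $x$ is a linear combination of words of length at most $R$, then $\chi_o'x\chi_o'\in\cA^{\chi_o}$.
Further, by the Cauchy--Schwarz inequality,
\[
\Big\|x-\frac1w\sum_o\chi_o'x\chi_o'\Big\|\leq(\delta+\delta^{1/2})\|x\|.
\]
Thus, on any finite-dimensional operator system of such elements, the inclusion in $\cA$ is approximated by completely positive contractions through the nuclear algebras $\bigoplus_o\cA^{\chi_o}$, and hence through matrix algebras.
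The result follows from Arveson's extension theorem.
\end{proof}

\section{A simple inductive limit}
\label{sec:system}

From now on we fix an admissible tuple $(G,G^+,u,G',T,\rho)$.
In this section we construct a simple, nuclear \ca{} $B$, a positive homomorphism $G\to K_0(B)$, and a compatible map $\TT(B)\to T$; see Proposition~\ref{prp:B}.

\begin{pgr}[A presentation of $G$]
Enumerate $G^+\setminus\{0\}$ as $x_1=u,x_2,\ldots$, and let $G_n$ be the subgroup generated by $x_1,\ldots,x_n$, with $G_0=0$.
Let $F_n$ be the free abelian group on $e_1,\ldots,e_n$, and let $g\mapsto\bar g$ be the homomorphism $F_n\to G_n$ with $\bar e_j=x_j$.

If $G_n/G_{n-1}$ is finite, let $m_n$ be its order, choose $w_n\in F_{n-1}$ with $\bar w_n=m_nx_n$, and set $\kappa_n=m_ne_n-w_n$.
Otherwise, set $m_n=0$ and $\kappa_n=0$.
Then $\kappa_1,\ldots,\kappa_n$ generate the kernel of $F_n\to G_n$.

We embed $T$ affinely and homeomorphically in the unit ball of a Hilbert space.
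\end{pgr}

\begin{lma}
\label{lma:ranks}
There are finite families $R_n$ of homomorphisms $\lambda\colon G_n\to\QQ$ with $\lambda(u)=1$, points $\tau_\lambda\in T$, and rational numbers $a_{\lambda\mu}>0$ for $\lambda\in R_n$ and $\mu\in R_{n-1}$, such that:
\begin{enumerate}[{\rm (i)}]
\item
For $\lambda\in R_n$ and $j\leq n$, we have $\lambda(x_j)>0$ and $|\lambda(x_j)-\rho(\tau_\lambda)(x_j)|<2^{-n}$.
\item
For $\lambda\in R_n$ with $n\geq2$, we have $\lambda|_{G_{n-1}}=\sum_\mu a_{\lambda\mu}\mu$ and
\[
\Big\|\tau_\lambda-\sum_\mu a_{\lambda\mu}\tau_\mu\Big\|<2^{2-n}.
\]
\item
The family $R_n$ spans $\Hom(G_n,\QQ)$, and the set
\[
\Omega_n=\big\{g\in G_n\setminus G^+:\lambda(g)\geq0\text{ for all }\lambda\in R_n\big\}
\]
is finite.
\end{enumerate}
\end{lma}
\begin{proof}
Let $E_n$ be the affine space of homomorphisms $G_n\to\RR$ with value $1$ at $u$.
Cover $T$ by finitely many nonempty open sets $U$ of diameter less than $2^{-n}$.
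For each $U$, choose a full-dimensional rational simplex $\Sigma_U\subseteq E_n$ whose interior contains $\rho(\overline U)|_{G_n}$.
Let $R_n$ list the vertices of all the $\Sigma_U$, and choose $\tau_\lambda\in U$ for each vertex $\lambda$ of $\Sigma_U$.
Each $x_j$ is an order unit, so (i) holds if the sets and simplices are small enough.

We can also arrange that each $U$ lies in a set $U'$ of the previous cover, and that $\Sigma_U$ restricts into the interior of $\Sigma_{U'}$.
The restriction of a vertex of $\Sigma_U$ is then a convex combination, with positive rational coefficients, of all members of $R_{n-1}$.
We may place as much of the weight as we like on the vertices of $\Sigma_{U'}$, which gives~(ii).

By Gordan's lemma, the monoid $\Gamma$ of all $g\in G_n$ with $\lambda(g)\geq0$ for every $\lambda\in R_n$ is finitely generated.
Let $y_1,\ldots,y_l$ be the nontorsion elements among its generators.
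Each $y_i$ is a nonzero affine function on $E_n$ that is nonnegative on every $\Sigma_U$, and hence positive on their interiors.
As $\rho$ is onto, $y_i$ is strictly positive on all states.
By \cite[Theorem~4.12]{Goo86}, there is $k\geq1$ such that every $ky_i$ is an order unit.
Each element of $\Gamma$ has the form $f+\sum_in_iky_i$ with $n_i\in\NN$ and $f$ in a fixed finite set.
Such an element is positive once some $n_i$ is large enough, which proves (iii).
\end{proof}

By (ii), we have $\Omega_{n-1}\subseteq\Omega_n$.
We set $r_n=|\Omega_n|+1$ and $M_n=\max(m_n,1)$.

\begin{pgr}[The data at stage $n$]
\label{pgr:data}
We will construct inductively a positive integer $h_n$, with $h_n\lambda$ integer-valued for all $\lambda\in R_n$, and a finite set $\cT_n$ of types with $n$ labels.
For $t\in\cT_n$, the homomorphism $\xi_t\colon F_n\to K^0(Y_t)$ given by $\xi_t(e_j)=P_j^+-P_j^-+\Delta_j$ will satisfy
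\begin{equation}
\label{eq:relation}
\xi_t(\kappa_j)=O_j-I_j\qquad\text{for }j\leq n.
\end{equation}
For each $\lambda\in R_n$, the set $\cT_n$ will contain the \emph{basic type} $\lambda$.
Its space is a point, $P_n^+$ has rank $h_n\lambda(x_n)$, and $\Delta_j$ has rank $h_n\lambda(x_j)$ for $j<n$.
Here and below, bundles that are not mentioned are zero.

Every network over $\cT_n$ will have a \emph{restriction} over $\cT_{n-1}$, which satisfies (N2) and (N3).
We call a network \emph{regular} if all its iterated restrictions satisfy (N1).
Let $\cA_n\supseteq\cD_n$ be the algebras of Paragraph~\ref{pgr:algebra}, for a set of representatives of all regular networks over $\cT_n$.

Each separable subalgebra of a nuclear \ca{} is contained in a separable, nuclear one.
By Proposition~\ref{prp:nuclear}, we may choose a separable, nuclear subalgebra $B_n\subseteq\cA_n$ that contains the image of $\bigoplus_tC(Y_t)$ and the entries of all $s_j$ and $d_j$.
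We also require that $B_n\otimes\KK$ contain the image of $B_{n-1}$ under the connecting map of Paragraph~\ref{pgr:connecting}.

The maps $\xi_t$ combine to a homomorphism $F_n\to K_0(B_n)$.
It vanishes on $\kappa_j$, by \eqref{eq:relation} and the existence of $s_j$.
It is positive on $e_j$, by the existence of $d_j$.
Thus we obtain
\[
\xi_n\colon G_n\to K_0(B_n),\qquad\text{with }\xi_n(x_j)\geq0\text{ for }j\leq n.
\]
The network over a point with a single node of basic type $\lambda$ defines a character $\sigma_\lambda$ of $\cA_n$, and $(\sigma_\lambda)_*\xi_n=h_n\lambda$.

We fix a projection $p\in B_1\otimes\KK$ of class $\xi_1(u)$, and we write $p$ for its images as well.
For each $k$ we fix a countable set of positive elements of $B_k$ that meets every ideal in a dense subset of its positive part.
At each stage $n\geq2$ we attend to one element from these sets with $k<n$, in such a way that every element is attended to eventually.
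\end{pgr}

\begin{pgr}[Finite-dimensional representations]
\label{pgr:reps}
Let $n\geq2$, and assume that stage $n-1$ is complete.
Let $b\in B_{n-1}\otimes\KK$ be the image of the element attended to.
Evaluation at a point of a network is a finite-dimensional representation of $\cA_{n-1}$.
Choose one that does not annihilate $b$, unless $b=0$.
A suitable multiple $\pi'$ of it, with multiplicity divisible by $n!$, satisfies $\pi'_*\xi_{n-1}=\sum_\mu c_\mu h_{n-1}\mu$ with $c_\mu\in n!\ZZ$.

If $h_n$ is large and sufficiently divisible, then the numbers $k_{\lambda\mu}=h_na_{\lambda\mu}/h_{n-1}-c_\mu$ are positive multiples of $n!$.
For $\lambda\in R_n$, set
\[
\pi_\lambda=\pi'\oplus\bigoplus_{\mu\in R_{n-1}}\sigma_\mu^{\oplus k_{\lambda\mu}}.
\]
Then $\pi_\lambda$ is an $n!$-fold multiple of a representation, and $(\pi_\lambda)_*\xi_{n-1}=h_n\lambda|_{G_{n-1}}$.
We take $h_n$ so large that
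\begin{equation}
\label{eq:hn}
\rank\pi'(p)+h_{n-1}\sum_\mu|c_\mu|\leq2^{-n}h_n.
\end{equation}
For $n=1$, we set $h_1=1$ and $\cT_0=\varnothing$.
\end{pgr}

\begin{pgr}[The types of stage $n$]
\label{pgr:types}
We first define \emph{cores}, which are types satisfying \eqref{eq:relation}.
There are up to three \emph{new} cores:
\begin{itemize}
\item the \emph{source}, over a point, with $P_n^+$ of rank $1$ and $O_n$ of rank $m_n$;
\item the \emph{sink}, over a point, with $P_n^-$ of rank $1$ and $I_n$ of rank $m_n$;
\item if $m_n>0$, the \emph{twist}, over $\CC P^1$ with Hopf bundle $\Theta$, with $P_n^+=\Theta$ and $O_n=\Theta^{\otimes m_n}$, and with $P_n^-$ and $I_n$ trivial of rank $1$.
\end{itemize}

Further, each $t\in\cT_{n-1}$ has a \emph{derived} core.
Start with the $M_n$ pullbacks of $t$ along the coordinate maps of $Y_t^{M_n}$.
We call them the \emph{parts} of the derived core.
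\begin{itemize}
\item
If $t$ does not descend from a twist, take the direct sum of the parts.
\item
If $t$ descends from the twist of stage $j$, then inductively $I_j$ is a trivial line bundle, $O_j$ is a line bundle, and all other $I_i$ and $O_i$ vanish.
In this case we connect the parts in series.
Writing $O^{(c)}$ for the $c$-th pullback of $O_j$, tensor the $c$-th part with $O^{(1)}\otimes\cdots\otimes O^{(c-1)}$.
This identifies the bundle $O_j$ of each part with the bundle $I_j$ of the next.
Take direct sums of the bundles $P_i^\pm$ and $\Delta_i$, and take $I_j$ from the first part and $O_j$ from the last.
\end{itemize}
This defines the bundles with labels $j<n$, and \eqref{eq:relation} holds for these labels.

If $m_n=0$, all bundles with label $n$ are zero.
Suppose that $m_n>0$.
All our spaces are products of complex projective spaces.
The \emph{power map} that raises every homogeneous coordinate to the $q$-th power sends each line bundle to its $q$-th tensor power.
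The ring $K^0/m_nK^0$ of such a space is finite and generated by line bundles.
Hence, for suitable $q$, the power map sends each class to its rank modulo $m_n$.
The class assigned to $w_n$ has rank divisible by $m_n$.
We pull everything back along this power map, so that this class becomes divisible by $m_n$.
We then write it as $m_n(P_n^+-P_n^-)$, where $P_n^\pm$ are sums of line bundles.
This completes the derived core.

Fix $\lambda_n\in R_n$.
To \emph{pad} a core, multiply its space by $\CC P^{D_n}$, with Hopf bundle $\Lambda$, and add $K_n$ copies of the basic type $\lambda_n$ tensored with $\Lambda$.
Here $K_n=2^nM_nd$, where $d\geq1$ is such that $p$ is subequivalent to the unit of $M_d(B_{n-1})$; for $n=1$ we take $d=1$.
We choose $D_n\geq1$ such that
\begin{equation}
\label{eq:Dn}
D_n\geq K_nh_n\lambda_n\Big(g+\sum_{j\leq n}r_jx_j\Big)\qquad\text{for all }g\in\Omega_{n+1}\cap G_n.
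\end{equation}

The set $\cT_n$ consists of the basic types and the padded cores.
Each type descends from a basic type or a new core of some stage, which we call its \emph{origin}.
\end{pgr}

\begin{pgr}[The connecting maps]
\label{pgr:connecting}
The restriction of a network over $\cT_n$ is defined as follows.
Replace each node that has a derived core by the $M_n$ parts of this core, at the same position.
Discard all paddings and all other nodes.
For $j<n$, keep $d_j$, replace $S_a$ by the set of all parts of its members, and supplement $s_j$ by the identifications between consecutive parts in series.
Conditions (N2) and (N3) are inherited.
The same definitions, including regularity, apply to $k$-linked networks.

Each part of a node $\nu$ carries the line bundle $H(\nu)$, for a fixed line bundle $H$ on $Y_{t(\nu)}$.
Realize these bundles $H$ as orthogonal projections in $C(Y_t)\otimes\KK$.
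Evaluation on restricted networks then gives a $*$-homomorphism
\[
\res\colon\cA_{n-1}\to\cA_n\otimes\KK.
\]
Indeed, it sends $\cD_{n-1}$ to matrices over $\cD_n$, and it sends $s_j$ and $d_j$ to combinations of the new $s_j$ and $d_j$ with matrices over $\cD_n$.

A second $*$-homomorphism $\cA_{n-1}\to\bigoplus_tC(Y_t)\otimes\KK\to\cA_n\otimes\KK$ is given by $\pi_\lambda$ on the basic type $\lambda$, and by $\Lambda^{\oplus K_n}\otimes\pi_{\lambda_n}$ on each padded core.
We let $\varphi_n$ be the direct sum of the two maps.
By the definition of the bundles $\Delta_j$, we have $(\varphi_n)_*\xi_{n-1}=\xi_n|_{G_{n-1}}$.

Using the maps $\varphi_n$, set
\[
B=p\Big(\varinjlim B_n\otimes\KK\Big)p.
\]
This is a unital, separable, nuclear \ca.
\end{pgr}

The following is a variant of the approximation property studied by Popa \cite{Pop97}.

\begin{dfn}
\label{dfn:corners}
A unital \ca{} $B$ has \emph{large finite-dimensional corners} if, for every finite, selfadjoint set $\cF\subseteq B$, every $\varepsilon>0$ and every $N\geq1$, there are a finite-dimensional \ca{} $Q$, a unital, completely positive (u.c.p.) map $\alpha\colon B\to Q$, and an embedding $\iota\colon Q\otimes M_N\to B$ such that $e=\iota(1)$ is nonzero and
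\[
\|\alpha(bb')-\alpha(b)\alpha(b')\|<\varepsilon,\qquad
\|be-\iota(\alpha(b)\otimes1)\|<\varepsilon,\qquad
\tau(e)>1-\varepsilon,
\]
for all $b,b'\in\cF$ and $\tau\in\TT(B)$.
\end{dfn}

Note that such an algebra has a tracial state, and that $e$ almost commutes with~$\cF$.

\begin{prp}
\label{prp:B}
The \ca{} $B$ is simple and has large finite-dimensional corners.
The maps $\xi_n$ induce a positive homomorphism $\xi\colon G\to K_0(B)$ with $\xi(u)=[1]$.
There is a continuous, affine map $\gamma\colon\TT(B)\to T$ such that $\tau_*\xi=\rho(\gamma(\tau))$ for all $\tau\in\TT(B)$.
\end{prp}
\begin{proof}
Let $b\neq0$ be as in Paragraph~\ref{pgr:reps}.
Then $\pi_\lambda(b)\neq0$ for every $\lambda\in R_n$.
Hence, $\varphi_n(b)$ dominates the image of a full element of $\bigoplus_tC(Y_t)\otimes\KK$, and so it is full in $B_n\otimes\KK$.
It follows that the inductive limit is simple.
The projection $p$ is nonzero at every stage, so $B$ is a full corner.
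This gives simplicity and the statement about~$\xi$.

For $n\geq2$, let $Q_n=\bigoplus_{\lambda\in R_n}M_{h_n}$, and view $\bigoplus_\lambda\pi_\lambda$ as a unital map from $p(B_{n-1}\otimes\KK)p$ to $Q_n$.
The second summand of $\varphi_n$ is the composition of this map with a $*$-homomorphism $Q_n\to p(B_n\otimes\KK)p$.
Let $p_{n,\lambda}$ be the image of the unit of the $\lambda$-th summand, and set $p_n=\sum_\lambda p_{n,\lambda}$.
Then $p-p_n=\res(p)$.

Both $\res(1)$ and $p_n$ come from $\bigoplus_tC(Y_t)\otimes\KK$.
The first has rank $M_n$ on padded derived cores, and vanishes on the other types.
The second has rank at least $K_n$ on padded cores.
By the choice of $K_n$, we get
\begin{equation}
\label{eq:small}
\tau(p-p_n)\leq2^{-n}\qquad\text{for all }\tau\in\TT(B).
\end{equation}
Each $\pi_\lambda$ is an $n!$-fold multiple.
After discarding any summands of $Q_n$ that vanish in $B$, and applying Arveson's theorem, we see that $B$ has large finite-dimensional corners.

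Set $\gamma_n(\tau)=\sum_{\lambda\in R_n}\tau(p_{n,\lambda})\tau_\lambda$.
For $n\geq3$, the projection $\sigma_{\mu'}(p_{n-1,\mu})$ has rank $h_{n-1}$ if $\mu'=\mu$, and is zero otherwise.
Thus, \eqref{eq:hn} and \eqref{eq:small} give
\[
\sum_{\mu\in R_{n-1}}\Big|\tau(p_{n-1,\mu})-\sum_{\lambda\in R_n}\tau(p_{n,\lambda})a_{\lambda\mu}\Big|\leq2^{1-n}.
\]
With Lemma~\ref{lma:ranks}(ii), this shows that $(\gamma_n)_n$ converges uniformly.
The limit $\gamma$ is continuous and affine, and it takes values in $T$ by \eqref{eq:small}.

Fix $j$.
At some finite stage, a projection of class $\xi(x_j)$ is subequivalent to a multiple of $p$.
Therefore, \eqref{eq:small} and Lemma~\ref{lma:ranks}(i) yield
\[
\tau_*\xi(x_j)=\lim_n\sum_{\lambda\in R_n}\tau(p_{n,\lambda})\lambda(x_j)=\rho(\gamma(\tau))(x_j).
\qedhere
\]
\end{proof}

\section{The order embedding}
\label{sec:order}

In this section we show that $\xi$ reflects positivity; see Theorem~\ref{thm:embedding}.
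The main step is the construction of networks in which a sum of classes over a long arc is obstructed.

\begin{pgr}[Tests]
\label{pgr:tests}
Fix a stage $m$ and integers $k,R\geq1$.
Let $c$ bound the ranks of all bundles $P_j^-$ of the types in $\cT_m$, and set $k_n=k(1+c)^{m-n}$ for $0\leq n\leq m$.
Fix $N>2k_0R$, and set $\ell=2N+2R$.
In $\ZZ/\ell$, we call $\{1,\ldots,N\}$ the \emph{window}, and we call the $R$ positions on either side of it the \emph{collar}.

An \emph{$n$-test} is a regular, $n$-linked network over $\cT_m$ with positions in $\ZZ/\ell$, in which the origin of every type has stage at most $n$, and $f_\nu$ is constant for every node $\nu$ in the collar.
Given such a test, and $i$ in the window, set
\[
\xi^i(g)=\sum_\nu\xi_{t(\nu)}(g)(\nu),\qquad \Delta_j^i=\sum_\nu\Delta_j(\nu),
\]
where $\nu$ runs over the nodes at position $i$.
Let $\partial$ be the sum of the $L_\nu$ over the nodes in the collar.
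For $g=(g_i)_i\in F_n^N$ and $q=(q_i)_i\in\NN^N$, define
\[
\Xi_n(g,q)=\sum_{i=1}^N\Big(\xi^i(g_i-q_ie_n)+q_i\Delta_n^i+\sum_{n<j\leq m}r_j\Delta_j^i\Big)+k_n\partial.
\]

Let $E_i$ be the orthogonal complement of the range of $d_n$ in the sum of the $P_n^+(\nu)$ at position $i$.
Its class is $\xi^i(e_n)-\Delta_n^i$.
Writing $1_i$ for the $i$-th unit vector, we get
\begin{equation}
\label{eq:step}
\Xi_n(g,q+1_i)=\Xi_n(g,q)-E_i.
\end{equation}
\end{pgr}

\begin{pgr}[Paddings do no harm]
\label{pgr:paddings}
Assume that $\bar g_i\in\Omega_{n+1}$ for all $i$.
Consider a node at a position $i$ of the window whose type $t$ has an origin of stage exactly $n$, and set $M=M_{n+1}\cdots M_m$.
Up to pullback along power maps, which are injective on rational cohomology, the contribution of this node to $\Xi_n(g,q)$ comes from $M$ copies of the origin and from a number of paddings.
Each of these lives on its own factor of $Y_t$.

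A padding added at stage $n'\geq n$ contributes $k'\Lambda$, tensored with a line bundle from the other factors, where $k'$ is an integer.
If $n'>n$, then
\[
k'=K_{n'}h_{n'}\lambda_{n'}\Big(\bar g_i+\sum_{n<j<n'}r_jx_j\Big).
\]
If $n'=n$, then $k'=K_nh_n\lambda_n(\bar g_i-q_ix_n)$.
In both cases, $k'\leq D_{n'}$ by \eqref{eq:Dn}.

The corresponding factor of the Chern polynomial is $(s+y+z)^{k'}$, where $z=c_1(\Lambda)$.
The class $z^{\max(k',0)}$ is nonzero, and its coefficient is $(s+y)^{\min(k',0)}$.
Suppose that the nodes in the window use independent copies of their spaces $Y_t$, and that the variables $z$ occur nowhere else.
To prove that $\Xi_n(g,q)$ is obstructed, we may then replace each padding factor by $(s+y)^b$ for some integer $b\leq0$.
\end{pgr}

\begin{prp}
\label{prp:tests}
Let $1\leq n\leq m$, and let $g\in F_n^N$ satisfy $\bar g_i\in\Omega_{n+1}$ for all $i$.
Then there is an $n$-test in which $\Xi_n(g,0)$ is obstructed.
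\end{prp}
\begin{proof}
We use induction on $n$.
Call $q\in\NN^N$ \emph{allowed} if $\bar g_i-q'x_n\in\Omega_n$ for all $i$ and all $0\leq q'<q_i$.
Then $q_i\leq|\Omega_n|<r_n$, so there are only finitely many allowed $q$, and $q=0$ is one of them.
We prove the following by descending induction on $\sum_iq_i$.

\smallskip

\textit{Claim: }\emph{For every allowed $q$, there is an $n$-test in which $\Xi_n(g,q)$ is obstructed, and in which every $\prec$-chain of label $n$ has at most $r_n-q_i$ members at each position $i$ of the window and at most one member outside the window.}

\smallskip

Set $g_i'=g_i-q_ie_n$, and note that $\bar g_i'\notin G^+$.

Suppose first that $\bar g_i'\notin\Omega_n$ for some $i$.
Then $\lambda(\bar g_i')<0$ for some $\lambda\in R_n$.
Let $t\in\cT_m$ descend from the basic type $\lambda$.
Take $X=Y_t$ and a single node of type $t$ at position $i$, with $f_\nu=\mathrm{id}$ and $L_\nu$ trivial.
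There are no lines of label at most $n$, so this is an $n$-test.
The copies of the origin contribute the negative integer $Mh_n\lambda(\bar g_i')$.
By Paragraph~\ref{pgr:paddings}, the class $\Xi_n(g,q)$ is obstructed.

Suppose from now on that $\bar g_i'\in\Omega_n$ for all $i$.
Then every $q+1_i$ is allowed.

\smallskip

\emph{Step 1: We find a network $\cN$ that has all the properties of an $n$-test, except that it is only $(n-1)$-linked, and in which $\Xi_n(g,q)+(k_{n-1}-k_n)\partial$ is obstructed.}
Let $a_i$ be the coefficient of $e_n$ in $g_i'$.
We distinguish four cases.

\textit{Case 1: }\emph{All $\bar g_i'$ lie in $G_{n-1}$.}
This cannot happen for $n=1$, since $0\in G^+$.
Choose $g_i''\in F_{n-1}$ with $g_i'-g_i''\in\ZZ\kappa_n$.
By induction on $n$, there is an $(n-1)$-test $\cN$ in which $\Xi_{n-1}(g'',0)$ is obstructed.
Its types have $I_n=O_n=0$, and so $\xi^i(g_i'')=\xi^i(g_i')$.
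Thus, $\Xi_{n-1}(g'',0)$ exceeds the required class by the bundle $\sum_i(r_n-q_i)\Delta_n^i$.
We conclude by Paragraph~\ref{pgr:obstructed}.

In the remaining cases we assume that Case~1 fails.
The types used in them have no lines of label less than $n$.

\textit{Case 2: }\emph{We have $m_n=0$.}
Then $a_i\neq0$ for some $i$.
Use a single node at position $i$, as above.
Let its type descend from the source of stage $n$ if $a_i<0$, and from the sink if $a_i>0$.
The copies of the origin contribute $-M|a_i|$, and Paragraph~\ref{pgr:paddings} applies.

\textit{Case 3: }\emph{We have $m_n>0$, and $a_i\neq a_{i+1}$ for some $i<N$.}
Use two nodes, descending from the source and the sink of stage $n$, over the product of their spaces and with trivial $L_\nu$.
Let $s_n$ match the $M$ copies of the source with the $M$ copies of the sink, one by one.
This network is regular.
Place the two nodes at positions $i$ and $i+1$, in the order for which the origins contribute $-M|a_i-a_{i+1}|$.
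Paragraph~\ref{pgr:paddings} applies again.

\textit{Case 4: }\emph{We have $m_n>0$, and all $a_i$ equal the same integer $a$.}
Since Case~1 fails, $m_n$ does not divide $a$.
Let $t\in\cT_m$ descend from the twist of stage $n$.
Take $X=Y_t^N$, and put one node of type $t$ at each position $i=1,\ldots,\ell$.
For $1\leq i\leq N$, let $f_i$ be the $i$-th coordinate map, and let $f_{N+R+i}$ be $f_i$ followed by complex conjugation on $Y_t$.
In the collar, let $f_i$ be constant.
Let $L_1$ be trivial, and set $L_{i+1}=L_i\otimes f_i^*O_n$.

Conjugation sends line bundles to their duals, so $L_{\ell+1}$ is trivial.
We can therefore let $s_n$ map the bundle $O_n$ of each node onto the bundle $I_n$ of the next, all around the circle.
This network is regular, since in each restriction the relation $\to$ forms a single cycle or is empty.

The window contains $NM$ copies of the twist, connected in series.
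Up to power maps, let $\Theta_1,\ldots,\Theta_{NM}$ be their Hopf bundles.
Set $z_l=m_nc_1(\Theta_l)$, and let $y_l$ be as in Lemma~\ref{lma:fraction}.
Since $z_l^2=0$, the $l$-th copy contributes the factor
\[
\Big(\frac{s+y_{l-1}+z_l/m_n}{s+y_{l-1}}\Big)^a=\Big(\frac{s+y_l}{s+y_{l-1}}\Big)^{a/m_n}
\]
to the Chern polynomial.
These factors multiply to $((s+y_{NM})/s)^{a/m_n}$.
The collar contributes $s^{k_{n-1}R}(s+y_{NM})^{k_{n-1}R}$.
By Paragraph~\ref{pgr:paddings}, the paddings may be replaced by nonpositive integer powers of the $s+y_l$.
The sum of all exponents is then an integer, at most $2k_0R<NM$.
By Lemma~\ref{lma:fraction}, the class is obstructed.

\smallskip

\emph{Step 2: We define $d_n$ on the lines of $\cN$ outside the window.}
Let $t_0\in\cT_m$ descend from a basic type of stage $n$.
It has $P_n^+\neq0$, and it has no lines of label at most $n$.
For each line $b$ of $\cN$ that has label $n$ and lies outside the window, add a node $\mu$ of type $t_0$ at the position of $b$, with $f_\mu$ constant and $L_\mu=b$.
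Let $d_n$ embed $b$ in $P_n^+(\mu)$, and set $S_b=\{\mu\}$.

Each line at a node $\nu$ in the collar is isomorphic to $L_\nu$.
So the new bundle $\partial$ is a summand of $1+c$ copies of the old one.
As $k_{n-1}=(1+c)k_n$, the class $\Xi_n(g,q)$ is obstructed in the enlarged network.

\smallskip

\emph{Step 3: We define $d_n$ on the lines of $\cN$ inside the window.}
For each $i$, let $\cN_i$ be an $n$-test as in the claim for $q+1_i$.
By \eqref{eq:step}, the class $\Xi_n(g,q)-E_i$ is obstructed in $\cN_i$.
If $E_i=0$ for some $i$, then $\cN_i$ already proves the claim for $q$.
Assume that $E_i\neq0$ for all $i$.

Let $b$ be a line of $\cN$ of label $n$ at position $i$.
Multiply the current base space by a new copy of $\PP(E_i)$, with tautological line bundle $L_0$.
Add a copy of $\cN_i$, pulled back and tensored with $b\otimes L_0^*$, and let $S_b$ be the set of its nodes.
Let $d_n$ map $b$ into $b\otimes L_0^*\otimes E_i$ by the tautological embedding.
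By the definition of $E_i$, the map $d_n$ remains isometric.
By Lemma~\ref{lma:graft}, the class $\Xi_n(g,q)$ remains obstructed.
Do this successively for all such lines $b$.

It remains to check the conditions.
The maps $s_j$, and the maps $d_j$ with $j<n$, preserve $\cN$ and each attached network.
This gives (N1), regularity and (N2).
Two lines of label $n$ that do not belong to the same attached network are comparable only when one is a line $b$ of $\cN$ and the other belongs to the network attached to $b$.
Otherwise, they satisfy the disjointness condition in (N3).
Thus, a chain of label $n$ consists of a chain in one attached network, and possibly the line to which that network is attached.
If that line lies at position $i$ of the window, the count at $i$ is at most $r_n-(q_i+1)+1$, and the other counts are unchanged.
If it lies outside the window, the chain has one member.
This proves (N3) and the claim.
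\end{proof}

\begin{thm}
\label{thm:embedding}
For $g\in G$, we have $\xi(g)\in K_0(B)^+$ if and only if $g\in G^+$.
\end{thm}
\begin{proof}
By Proposition~\ref{prp:B}, the map $\xi$ is positive.
Suppose that $g\notin G^+$ and $\xi(g)\geq0$.
Then there is $m$ with $g\in G_m$ and $\xi_m(g)\in K_0(B_m)^+$.
Applying the characters $\sigma_\lambda$, we see that $g\in\Omega_m\subseteq\Omega_{m+1}$.

Lift $g$ to $\tilde g\in F_m$, and write $\xi_t(\tilde g)=Q_t^+-Q_t^-$ with bundles $Q_t^\pm$, for $t\in\cT_m$.
These define projections $Q^\pm$ over $\cD_m$.
After adding the same trivial bundle to all of them, we have a matrix $v$ over $\cA_m$ with $v^*v=Q^-$ and $vv^*\leq Q^+$.
Choose $v_0=Q^+v_0Q^-$ with $\|v-v_0\|<1$ whose entries are linear combinations of words in the generators.
Then there is $R\geq1$ such that, in every regular network, $v_0$ is fibrewise injective on $Q^-$ and moves positions by at most $R$.

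Let $k\geq1$ bound the ranks of the $Q_t^+$.
Apply Proposition~\ref{prp:tests} with these values of $m,k,R$, with $n=m$, and with $g_i=\tilde g$ for all $i$.
We obtain a regular network in which $\sum_{i=1}^N\xi^i(\tilde g)+k\partial$ is obstructed.

In this network, $v_0$ embeds the part of $Q^-$ over the window into the part of $Q^+$ over the window and the collar.
The part of $Q^+$ over the collar is a summand of $k\partial$, because the maps $f_\nu$ are constant there.
Hence, $\sum_{i=1}^N\xi^i(\tilde g)+k\partial$ is the class of a bundle, which is a contradiction.
\end{proof}

\section{Prescribing the invariant}
\label{sec:surgery}

In this section we remove the unwanted classes and traces of $B$, and we prove Theorem~\ref{thmA}.

\begin{pgr}[An algebra of paths]
\label{pgr:paths}
Let $B$ be a unital, simple, separable, nuclear \ca{} with large finite-dimensional corners.
Let $C$ be a simple, nuclear, infinite-dimensional, unital sub-\ca{} of $B\otimes\JS$.
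Set
\[
P=\big\{a\in C([0,1],B\otimes\JS):a(0)\in B\otimes1,\ a(1)\in C\big\}.
\]
This is a unital, separable, nuclear \ca{} with simple fibres.
The inclusion $B\to B\otimes\JS$ is an isomorphism on K-theory \cite{JS99}, so its mapping cone has trivial K-theory.
Hence, evaluation at $1$ induces an isomorphism $K_*(P)\cong K_*(C)$.

Under this isomorphism, $K_0(P)^+$ consists of the classes in $K_0(C)^+$ whose image in $K_0(B\otimes\JS)\cong K_0(B)$ lies in $K_0(B)^+$.
One inclusion is clear.
For the other, note that $B\otimes\JS$ has stable rank one \cite{Ror04}, so projections with the same class are homotopic in $B\otimes\JS\otimes\KK$.
\end{pgr}

The next lemma is a matrix form of the excision of states.

\begin{lma}
\label{lma:cone}
Let $\sigma\colon C\to M_k$ be u.c.p., let $\cF\subseteq C$ be finite, and let $\varepsilon>0$ satisfy $\|\sigma(c^*c)-\sigma(c)^*\sigma(c)\|<\varepsilon^2$ for $c\in\cF$.
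Then there is an embedding $j\colon C_0((0,1],M_k)\to C$ such that
\[
\|cj(f)-j(\sigma(c)f)\|\leq\varepsilon\|f\|,\qquad |\tau(j(f))|\leq\varepsilon\|f\|,
\]
for all $f$, all $c\in\cF$, and all $\tau\in\TT(C)$.
\end{lma}
\begin{proof}
Represent $C$ irreducibly.
The image contains no nonzero compact operators.
By Glimm's lemma for completely positive maps \cite[Proposition~1.7.1]{BO08}, there are orthonormal vectors $v_1,\ldots,v_k$ such that the matrix $(\langle cv_l,v_i\rangle)_{i,l}$ is as close as we like to $\sigma(c)$, for $c\in\cF\cup\cF^*\cF$.

By Kadison's transitivity theorem and projectivity of the cone over $M_k$, the matrix units on these vectors lift to an order zero map into $C$.
Applying functional calculus to this map, we obtain elements $y_1,\ldots,y_k\in C$ and a positive contraction $h\in C$ with $y_iv_1=v_i$, with $hv_1=v_1$, and with $y_i^*y_lh=\delta_{il}h$.

Excise the pure state of $v_1$ \cite[Theorem~1.4.10]{BO08} on the elements $y_i^*cy_l$, by a positive element $z\in\overline{hCh}$ of norm one.
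Let $H$ be the closure of $(z-\frac12)_+C$.
Then the row $U=(y_1,\ldots,y_k)$ is isometric on the Hilbert module $H^k$.
For $c\in\cF\cup\cF^*\cF$, the compression of $U^*cU$ to $H^k$ is as close as we like to $\sigma(c)$.
Thus, we can arrange that $\|cU-U\sigma(c)\|\leq\varepsilon$ on $H^k$ for $c\in\cF$.

Since $C$ is simple and infinite-dimensional, $H\cap H^*$ contains a positive element $z'$ with spectrum $[0,1]$ whose rank is at most $\varepsilon/k$ in every tracial state.
Then $j(f)=\sum_{i,l}y_if_{il}(z')y_l^*$ is as required.
\end{proof}

\begin{lma}
\label{lma:theta}
For every finite $\cF\subseteq P$ and every $\varepsilon>0$, there is a u.c.p.\ map $\theta\colon P\to P$ that is multiplicative on $\cF$ up to $\varepsilon$, and that satisfies:
\begin{enumerate}[{\rm (i)}]
\item
We have $\|\theta(a)(t)\|>\|a\|-\varepsilon$ for all $a\in\cF$ and $t\in[0,1]$.
\item
The maps $a\mapsto\theta(a)(1)$ and $a\mapsto a(1)$ are joined by a path of unital, $*$-linear maps $P\to C$ that are multiplicative on $\cF$ up to $\varepsilon$.
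\item
We have $|\tau(\theta(a)(1))-\tau(a(1))|<\varepsilon$ for all $a\in\cF$ and $\tau\in\TT(C)$.
\item
For every $\tau\in\TT(P)$ there is $\tau'\in\TT(C)$ with $|\tau(\theta(a))-\tau'(a(1))|<\varepsilon$ for all $a\in\cF$.
\end{enumerate}
\end{lma}
\begin{proof}
Below, `almost' means with an error that can be made arbitrarily small on any given compact set.
We use three standard facts, each obtained by passing to an ultraproduct.
On a simple, unital \ca, almost multiplicative u.c.p.\ maps are almost isometric.
Almost tracial states are almost equal to tracial states.
Finally, by nuclearity and the Choi--Effros theorem, uniformly bounded, unital, $*$-linear, almost multiplicative maps on $P$ are almost equal to u.c.p.\ maps.
We construct $\theta$ as a perturbation of a composition $\theta''\theta'$.

\smallskip

\emph{The map $\theta'$ copies all fibres into the fibre at $1$.}
Since $\JS$ is quasidiagonal and $B$ has large finite-dimensional corners, there is an almost multiplicative u.c.p.\ map $\sigma\colon B\otimes\JS\to M_k$.
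Apply Lemma~\ref{lma:cone} to $\sigma|_C$.
For $s\in[0,1]$, define $\beta_s\colon P\to C$ by
\[
\beta_s(a)=a(1)+j\big(t\mapsto\sigma(a(1-st))-\sigma(a(1))\big).
\]
By the first estimate in Lemma~\ref{lma:cone}, the maps $\beta_s$ are almost multiplicative.
By the second, $\tau(\beta_s(a))$ is almost $\tau(a(1))$ for all $\tau\in\TT(C)$.
Further, $\beta_1(a)j(f)$ is almost $j(t\mapsto\sigma(a(1-t))f(t))$, uniformly for $\|f\|\leq1$.
As $\sigma$ is almost isometric, it follows that $\|\beta_1(a)\|$ is at least almost $\|a\|$.
Let $\theta'(a)$ be the path $a$ followed by the path $s\mapsto\beta_s(a)$.

\smallskip

\emph{The map $\theta''$ copies the fibre at $1$ into all fibres.}
There is a path of unitaries $(w_t)_t$ in $\JS\otimes\JS$ with $w_0=1$ such that $w_1(1\otimes z)w_1^*$ is almost $z\otimes1$.
Indeed, $\JS$ has approximately inner half flip \cite{JS99}, and the unitary group of $\JS\otimes\JS\cong\JS$ is connected.
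Choose an almost multiplicative u.c.p.\ map $\omega\colon\JS\to M_N$.
Apply $\omega\otimes\mathrm{id}$ to $w_t(1\otimes z)w_t^*$, and append a short linear path.
This gives a path of almost multiplicative u.c.p.\ maps $\omega_t\colon\JS\to M_N\otimes\JS$ with $\omega_0(z)=1\otimes z$ and $\omega_1(z)=\omega(z)\otimes1$.

Now choose $\alpha$, $\iota$ and $e$ as in Definition~\ref{dfn:corners} for this $N$, and set
\[
\sigma_t=(\iota\otimes\mathrm{id})(\alpha\otimes\omega_t)\colon B\otimes\JS\to eBe\otimes\JS.
\]
These maps are u.c.p.\ and almost multiplicative.
The map $\sigma_1$ takes values in $B\otimes1$, and $\sigma_0(x)$ is almost $exe$.
For $a\in P$, concatenate the two paths
\[
t\mapsto(1-e)a(0)(1-e)+\sigma_{1-t}(a(1)),\qquad
t\mapsto(1-e)a(t)(1-e)+\sigma_0(a(1)).
\]
The result starts in $B\otimes1$ and ends almost at $a(1)$.
Add the linear correction that makes it end exactly at $a(1)$, and call the resulting element $\theta''(a)\in P$.

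Then $\theta''$ is almost multiplicative and does not change the fibre at $1$.
Since the $\sigma_t$ are almost isometric, every fibre of $\theta''(a)$ has norm at least almost $\|a(1)\|$.
For $\tau\in\TT(B\otimes\JS)$, the number $\tau(e)$ is almost $1$, and $\tau\sigma_t/\tau(e)$ restricts to an almost tracial state on $C$.
Every tracial state of $P$ lies in the closed convex hull of the tracial states of the fibres.
So its composition with $\theta''$ is almost of the form $a\mapsto\tau'(a(1))$ with $\tau'\in\TT(C)$.

Choosing first $\theta'$ and then $\theta''$, we obtain (i)--(iv).
\end{proof}

\begin{thm}
\label{thm:surgery}
Let $B$ and $C$ be as in Paragraph~\ref{pgr:paths}.
Then there is a unital, simple, separable, nuclear \ca{} $A$ with isomorphisms $K_*(A)\cong K_*(C)$ and $\TT(A)\cong\TT(C)$ that preserve the class of the unit and the pairing.
Under these, $K_0(A)^+$ consists of the classes in $K_0(C)^+$ whose image in $K_0(B)$ is positive.
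\end{thm}
\begin{proof}
We choose inductively finite sets $\cF_n\subseteq P$, numbers $\varepsilon_n>0$ with $\varepsilon_{n+1}\leq\varepsilon_n/2$, and maps $\theta_n$ as in Lemma~\ref{lma:theta} for $(\cF_n,\varepsilon_n)$.
Write $\theta_{n,k}=\theta_{k-1}\cdots\theta_n$ for $k\geq n$, and let $\theta_{n,\infty}\colon P\to\ell^\infty(P)/c_0(P)$ be the induced map.
We require that $\cF_{n+1}$ contain $\theta_n(\cF_n)$, and that it contain the images under all $\theta_{k,n+1}$ of the first $n$ terms of a fixed dense sequence in $P$.

Then $\theta_{n,\infty}$ is multiplicative on $\cF_n$ up to $2\varepsilon_n$.
The closure $A$ of the increasing union of the sets $\theta_{n,\infty}(\cF_n)$ is a generalized inductive limit with completely positive, contractive connecting maps.
It is nuclear by \cite[Proposition~5.1.3]{BK97}.

The pair $(\cF_{n+1},\varepsilon_{n+1})$ is chosen after $\theta_n$.
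Hence, we can make any finitely many algebraic relations between elements of $\theta_n(\cF_n)$ and other elements of $P$ \emph{persist} in $A$, with an error as small as we like.

\smallskip

\emph{We show that $A$ is simple.}
Let $a\in\cF_n$.
By Lemma~\ref{lma:theta}(i), the element $(|\theta_n(a)|-\|a\|+\varepsilon_n)_+$ is nonzero in every fibre, and is therefore full in $P$.
Make a relation that witnesses this persist.
Then $\theta_{n,\infty}(a)$ has norm at least $\|a\|-2\varepsilon_n$ in every nonzero quotient of $A$.
Since $\theta_{n,\infty}$ is contractive, every nonzero quotient map is isometric.

\smallskip

\emph{We compute the K-theory.}
Let $\mathcal{G}_n$ be the finite set of matrices over $\cF_n$, of size at most $n$, that are within $\frac1{10}$ of a projection or a unitary.
Evaluation at $1$ is an isomorphism on K-theory.
By Lemma~\ref{lma:theta}(ii), applied to a larger set and a smaller tolerance, we may thus assume that $\theta_n(x)$ has the same class as $x$ for every $x\in\mathcal{G}_n$.
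Make all equalities between the classes of these elements $\theta_n(x)$ persist.

Projections, unitaries and equivalences over $A$ lift approximately to all late stages.
Hence, $[\theta_{n,\infty}(x)]\mapsto\lim_k[\theta_{n,k}(x)]$ defines a homomorphism $K_*(A)\to K_*(P)$, the sequence being eventually constant.
It preserves the unit and positivity, and it is injective by persistence.
The sets $\cF_n$ become dense in $P$, so it is surjective, and it maps $K_0(A)^+$ onto $K_0(P)^+$.
Now apply Paragraph~\ref{pgr:paths}.

\smallskip

\emph{We compute the traces.}
Let $\tau\in\TT(C)$.
By Lemma~\ref{lma:theta}(iii), the formula $\tilde\tau(\theta_{n,\infty}(a))=\lim_k\tau(\theta_{n,k}(a)(1))$ defines $\tilde\tau\in\TT(A)$, and
\[
|\tilde\tau(\theta_{n,\infty}(a))-\tau(a(1))|\leq2\varepsilon_n\qquad\text{for }a\in\cF_n.
\]
It follows that $\tau\mapsto\tilde\tau$ is affine, continuous, injective, and compatible with the pairings.

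Let $\tau_0\in\TT(A)$.
The state $\tau_0\theta_{n+1,\infty}$ is tracial on $\cF_{n+1}$ up to $4\varepsilon_{n+1}$.
We may choose $(\cF_{n+1},\varepsilon_{n+1})$ so that every such state is within $\varepsilon_n$ of a tracial state on the set $\theta_n(\cF_n)$.
Then Lemma~\ref{lma:theta}(iv) gives $\tau_n\in\TT(C)$ such that $\tilde\tau_n$ is within $4\varepsilon_n$ of $\tau_0$ on $\theta_{n,\infty}(\cF_n)$.
Thus $\tilde\tau_n\to\tau_0$.
Since the range of $\tau\mapsto\tilde\tau$ is compact, this map is surjective.
\end{proof}

\begin{pgr}[An existence theorem]
\label{pgr:existence}
We use the following consequence of \cite[Theorems~B and~3.9]{CGSTW23}.
Let $C$ and $D$ be unital, simple, separable, nuclear \ca{s} with tracial states.
Assume that $C$ satisfies the Universal Coefficient Theorem (UCT) and that $D$ is $\JS$-stable.
Let $\xi\colon K_0(C)\to K_0(D)$ be a homomorphism with $\xi([1])=[1]$, and let $\gamma\colon\TT(D)\to\TT(C)$ be a continuous, affine map with $\tau_*\xi=\gamma(\tau)_*$ for all $\tau\in\TT(D)$.
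Then $\xi$ is induced by a unital embedding $C\to D$.
\end{pgr}

\begin{proof}[Proof of Theorem~\ref{thmA}]
We recalled in the introduction that (ii) implies (i).
Assume (i), and set
\[
G^{++}=\{0\}\cup\big\{g\in G:\rho(\tau)(g)>0\text{ for all }\tau\in T\big\}.
\]
Then $G^+\subseteq G^{++}$, and $(G,G^{++},u)$ is a simple, weakly unperforated ordered group with the same states as $(G,G^+,u)$.
By Elliott's theorem \cite{Ell96}, the tuple $(G,G^{++},u,G',T,\rho)$ is the Elliott invariant of a unital, simple, separable inductive limit $C$ of subhomogeneous \ca{s}.
In particular, $C$ is nuclear and satisfies the UCT.
Tensoring with $\JS$ does not change this invariant, so we may assume that $C$ is infinite-dimensional.

Let $B$, $\xi$ and $\gamma$ be as in Proposition~\ref{prp:B}.
By Paragraph~\ref{pgr:existence}, there is a unital embedding $C\to B\otimes\JS$ that induces $\xi$.
Let $A$ be given by Theorem~\ref{thm:surgery}.
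It has the required groups, unit, traces and pairing.
It is stably finite, being simple with a tracial state.
Finally, by Theorem~\ref{thm:embedding}, we have
\[
K_0(A)^+=G^{++}\cap\xi^{-1}\big(K_0(B)^+\big)=G^+.
\qedhere
\]
\end{proof}

We do not claim that the algebra $A$ satisfies the UCT or has stable rank one.
By Proposition~\ref{prp:localGlobal}, it cannot always be embedded in an AH algebra by a map that reflects the order on $K_0$.
The following remains open.

\begin{pbm}
Which admissible tuples are Elliott invariants of simple, approximately subhomogeneous \ca{s}?
\end{pbm}

\end{document}
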